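\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{booktabs,enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\EH}{\operatorname{EH}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\cL}{\mathcal L}
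\newcommand{\MM}{Mart\'in-Merch\'an}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Nonformality with minimal second Betti number]
 {A nonformal manifold with holonomy $\Spin(7)$ and minimal second Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a compact nonformal eight-manifold with holonomy $\Spin(7)$
and $b_2=3$. By a theorem of Cavalcanti, no smaller value is possible.
The manifold is glued from an asymptotically cylindrical Calabi--Yau
fourfold and the product of a circle with an asymptotically cylindrical
$G_2$ manifold. Its Massey products measure the linking of four lines
with the real locus of a rational threefold, and they occur in all
degrees that the holonomy allows for triple products. Its Betti numbers
are $(b_2,b_3,b_4^+,b_4^-)=(3,5,297,137)$. The same threefold gives a
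compact simply connected nonformal manifold with holonomy $G_2$ and
$b_2=4$, which attains the bound of Crowley and Nordstr\"om.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The formality theorem for compact K\"ahler manifolds~\cite{DGMS} does not
extend to exceptional holonomy. \MM~\cite{MM} found a compact simply
connected nonformal manifold with holonomy $G_2$ and $b_2=11$. Starting
from her orbifold, Bazaikin~\cite{Bazaikin} obtained a compact manifold
with holonomy $\Spin(7)$, $b_2=22$ and a nontrivial Massey product of
degrees $(3,2,2)$. A note posted by Milivojevi\'c~\cite{Milivojevic}
describes a construction from the same flat eight-dimensional orbifold.

In the other direction, a small second Betti number forces formality.
It follows from Cavalcanti's work~\cite[Theorem~4]{Cavalcanti} that a
compact manifold with holonomy $\Spin(7)$ and $b_2\leq2$ is formal.
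Nagy and Nordstr\"om~\cite[Section~2.2]{NN} showed that the cohomological
hypothesis of that theorem no longer suffices when $b_2=3$. We prove that
the holonomy hypothesis itself no longer suffices.

\begin{theorem}\label{thm:main}
There is a compact simply connected eight-manifold $M$ with $b_2(M)=3$
that carries a metric of holonomy $\Spin(7)$ and is nonformal over $\Q$
and $\R$. More precisely, there are a basis $B,C,W$ of $H^2(M;\Q)$ and a
class $A\in H^3(M;\Q)$ for which the products
\begin{equation}\label{eq:fourproducts}
 \langle A,B,C\rangle,\qquad \langle B,C,W\rangle,\qquad
 \langle C,W,A\rangle,\qquad \langle W,A,B\rangle
\end{equation}
are defined, and every element of each product has pairing $\pm4$ with
the omitted fourth class. Hence the least second Betti number of a compact
nonformal manifold with holonomy $\Spin(7)$ is three.
\end{theorem}

The degrees in~\eqref{eq:fourproducts} exhaust those left possible by
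Fiorenza, Kawai, L\^e and Schwachh\"ofer
\cite[Corollary~5.5(3) and Remark~5.6]{FKLS}.

The construction does not start from a flat orbifold. We take a real
quadric bundle over $\CP^1$ whose real locus $L$ is a null-homologous
free quotient of $T^3$. It contains two conjugate pairs of lines that are
homologous but have opposite linking numbers with $L$. Let $X$ be the
blowup of the four lines. Its conjugation-invariant classes of degree two
have a basis $B,C$ with $BC=0$, and a primitive of this relation has a
nonzero integral over $L$.

A double cover $D\to X$ is a Calabi--Yau threefold with an antiholomorphic
involution $\sigma$ fixing two copies of $L$. We resolve
$(D\times\R)/\langle(\sigma,-1)\rangle$ to obtain an asymptotically
cylindrical $G_2$ manifold $N$. The resolution is twisted along one copy
of $L$, so it creates only one class $W$ of degree two. Finally, $D$ is an
anticanonical fiber in a double cover $Z$ of $X\times\CP^1$, and we put
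\begin{equation}\label{eq:M}
 M=(Z\setminus D)\cup_{S^1\times D}(S^1\times N).
\end{equation}
The first piece makes $M$ simply connected without adding to $b_2$.

\begin{corollary}\label{cor:numerical}
The Betti numbers of $M$ are $(1,0,3,5,434,5,3,0,1)$. Moreover,
\[
 (b_4^+,b_4^-)=(297,137),\qquad \chi(M)=432,\qquad \sgn(M)=160.
\]
\end{corollary}

Crowley and Nordstr\"om proved that a compact simply connected manifold
with holonomy $G_2$ and $b_2\leq3$ is formal~\cite[Theorem~1.14]{CN}.
The threefold $D$ shows that this bound is also sharp.

\begin{theorem}\label{thm:G2}
There is a compact simply connected seven-manifold with holonomy $G_2$,
with $(b_2,b_3)=(4,45)$, and with a triple Massey product that does not
contain zero.
\end{theorem}

Several ideas come from earlier work. That linking with the singular set
produces Massey products on a resolution is the mechanism of~\cite{MM}.
Multiplication of an exceptional class by a circle class is used
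in~\cite{Bazaikin,Milivojevic}, and we follow~\cite{Bazaikin} in deducing
full holonomy from nonformality. Unions of the form~\eqref{eq:M} are the
generalized connected sums proposed by Braun and
Sch\"afer-Nameki~\cite{BSN}, and the neck argument follows
\cite{Kovalev,DY}. The resolution is that of Joyce and
Karigiannis~\cite{JK}, which requires a harmonic one-form without zeros.
Chiu, Platt and Spicer~\cite{CPS} obtained such forms by collapsing a real
K3 fibration. We use their idea, with a separate proof because we also
need twisted forms.

Section~\ref{sec:massey} gives the criterion for the Massey products.
Sections~\ref{sec:threefold} and~\ref{sec:covers} construct $X$, $D$ and
$Z$, and Section~\ref{sec:gluing} constructs the metric.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:topology},
Theorem~\ref{thm:G2} in Appendix~\ref{sec:G2}, and
Corollary~\ref{cor:numerical} in Appendix~\ref{sec:betti}.

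Homology and cohomology are rational unless forms are involved. We omit
most wedge signs. A superscript $\sigma$ denotes the invariant part.

\section{Massey products in cyclic order}\label{sec:massey}
Let $\alpha_1,\alpha_2,\alpha_3$ be closed forms, let $p=\deg\alpha_1$,
and suppose $du=\alpha_1\alpha_2$ and $dv=\alpha_2\alpha_3$. The triple
Massey product is the set of classes of the forms
$\alpha_1v+(-1)^{p+1}u\alpha_3$. Two of its elements differ by an element
of the ideal generated by $[\alpha_1]$ and $[\alpha_3]$. On a closed
oriented manifold, the pairing with a class that annihilates $[\alpha_1]$
and $[\alpha_3]$ is therefore constant on the product. If the constant is
nonzero, the manifold is nonformal over $\R$. If the classes are rational,
the rational product is defined and lies in the real one, so the same
holds over $\Q$.

\begin{lemma}\label{lem:cyclic}
On a closed oriented eight-manifold, let $\alpha$ be a closed three-form
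and let $\beta,\gamma,\xi$ be closed two-forms, with classes $A,B,C,W$.
Suppose that
\[
 \alpha\beta=0,\qquad \beta\gamma=dv,\qquad \gamma\xi=0,\qquad
 \xi\alpha=dw,
\]
and put $\mu=\int\alpha v\xi$. Then the four
products~\eqref{eq:fourproducts} are defined, and every element of each
has pairing $\pm\mu$ with the omitted class.
\end{lemma}
\begin{proof}
We have $AB=BC=CW=WA=0$, so in each case the product is defined and the
omitted class annihilates both outer entries. The four products contain
the classes of $\alpha v$, $-v\xi$, $\gamma w$ and $-w\beta$. The first
two pairings are $\mu$. The last two are $\pm\int\beta\gamma w$, and
Stokes' theorem gives $\int dv\,w=\int v\,dw=-\mu$.
\end{proof}

\section{The real threefold and its linking period}\label{sec:threefold}
\subsection{A quadric bundle}
Put $p(u)=u_0^2+u_1^2$ and $q(u)=u_0^2+4u_1^2$. Consider triples
$(u,x,y)\in(\C^2)^3$ with $u\ne0$ and $(x,y)\ne0$, modulo
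$(u,x,y)\sim(au,bx,aby)$ for $a,b\in\C^*$. They form a $\CP^3$-bundle over
$\CP^1$, with projection $\pi(u,x,y)=[u]$. Let $X_0$ be the hypersurface
\begin{equation}\label{eq:X0}
 y_1y_2=p(u)x_0^2-q(u)x_1^2 .
\end{equation}
Write $F$ for the class of a fiber of $\pi$, and $H$ for the pullback of
the hyperplane class under
\begin{equation}\label{eq:P5}
 X_0\longrightarrow\CP^5,\qquad (u,x,y)\longmapsto[u\otimes x:y].
\end{equation}
This map embeds $\{x\ne0\}$ and separates it from $\{x=0\}$.

\begin{lemma}\label{lem:X0}
The threefold $X_0$ is smooth and rational, with $-K_{X_0}=2H$ and
$H^3=4$. The classes $H,F$ form a basis of $H^2(X_0)$, and $b_3(X_0)=2$.
\end{lemma}
\begin{proof}
The quartic $pq$ has simple roots, which gives smoothness. Solving
for $y_2$ gives rationality. With respect to the weights of $(a,b)$, the
ambient anticanonical class is $(4,4)$, the hypersurface has class
$(2,2)$, and $H=(1,1)$. The ambient bundle maps birationally onto a
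quadric in $\CP^5$. Hence $-K_{X_0}=2H$ and $H^3=4$.

The fibers of $\pi$ are smooth quadrics, except for four irreducible
cones. The discriminant $pq$ is not a square, so the generic fiber has
Picard rank one. Thus $X_0$ has Picard rank two, and $b_2=2$ by
rationality. Finally, $\chi(X_0)=2\cdot4-4=4$ gives $b_3=2$.
\end{proof}

Let $\sigma$ be complex conjugation and $L$ its fixed set. For
$u=(\cos\phi,\sin\phi)$ put $x_\pm=\sqrt p\,x_0\pm\sqrt q\,x_1$, so
that~\eqref{eq:X0} reads $y_1y_2=x_+x_-$. The formula
\[
 (y_1,y_2,x_+,x_-)=(z_1z_2,1,z_2,z_1)
\]
defines a double covering
\[
 J\colon(\R/2\pi\Z)\times\CP^1\times\CP^1\longrightarrow
 \pi^{-1}(\RP^1)\subset X_0
\]
with deck involution $(\phi,z_1,z_2)\mapsto(\phi+\pi,-z_1,-z_2)$. The
preimage of $L$ is the three-torus
\[
 \widehat L=(\R/2\pi\Z)\times\RP^1\times\RP^1 .
\]
The deck involution acts on $H^1(\widehat L)$ with eigenvalues $1,-1,-1$.
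In particular, $L$ is connected and orientable. The torus $\widehat L$
bounds
\[
 \Gamma=(\R/2\pi\Z)\times\{\Im z_1\geq0\}\times\RP^1,
\]
where the middle factor is a closed disc in $\CP^1$. Therefore $[L]=0$ in
$H_3(X_0)$.

\subsection{Four lines}
Choose $\tau_1,\tau_3\in\C^*$ and set $\tau_2=\bar\tau_1$,
$\tau_4=\bar\tau_3$. Put
\[
 (k_1,k_2,k_3,k_4)=(1,-1,2,-2),\qquad
 (\delta_1,\delta_2,\delta_3,\delta_4)=(1,-1,-1,1),
\]
\[
 f_j(u)=\sqrt{k_j^2+1}\,u_0+i\delta_j\sqrt{k_j^2+4}\,u_1,\qquad
 x^j=(ik_j,1).
\]
Let $\bar f_j$ be the linear form with conjugate coefficients. Since
$f_j\bar f_j=k_j^2p+q$, the equations
\begin{equation}\label{eq:lines}
 x=x^j,\qquad y_1=\tau_jf_j(u),\qquad y_2=-\tau_j^{-1}\bar f_j(u)
\end{equation}
define a section $\ell_j$ of $\pi$, which~\eqref{eq:P5} maps to a line.
The ratios $x_0/x_1=ik_j$ are distinct and nonreal. Hence the $\ell_j$
are disjoint from each other and from $L$. Conjugation exchanges $\ell_1$
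with $\ell_2$ and $\ell_3$ with $\ell_4$. As $H\ell_j=F\ell_j=1$, the four
lines are homologous, and their normal bundles have degree
$2H\ell_j-2=0$.

\begin{lemma}[Linking signs]\label{lem:linking}
For one orientation of $\Gamma$, the intersection numbers of $J|_\Gamma$
with $\ell_1,\ell_2,\ell_3,\ell_4$ are $1,1,-1,-1$.
\end{lemma}
\begin{proof}
The section $\ell_j$ is transverse to $\pi^{-1}(\RP^1)$, and its preimage
under $J$ is a loop $(\phi,z_1(\phi),z_2(\phi))$ with
\[
 z_2=\frac{\tau_jf_j(\cos\phi,\sin\phi)}{ik_j\sqrt p-\sqrt q},\qquad
 \frac{z_1}{z_2}=\frac{ik_j\sqrt p-\sqrt q}{ik_j\sqrt p+\sqrt q}.
\]
Up to a sign independent of $j$, we must count the points where $z_2$ is
real and $\Im z_1>0$, with the sign of $d(\Im z_2)/d\phi$. The imaginary
part of $z_1/z_2$ has the sign of $k_j$. We are thus counting upward
crossings of the positive real axis by $z_2$ if $k_j>0$, and of the
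negative real axis if $k_j<0$. The result is $\sgn(k_j)$ times the winding
number of $z_2$ about zero. The denominator of $z_2$ stays in the left
half-plane, so that winding number is $\delta_j$.
\end{proof}

\begin{lemma}\label{lem:generic}
The parameters can be chosen so that
\begin{enumerate}[label=\textup{(\roman*)}]
\item any three of the lines span $\CP^5$;
\item their four points in the quadric over $u=(1,0)$ are not coplanar,
and no two of these points lie on a line of that quadric.
\end{enumerate}
\end{lemma}
\begin{proof}
The allowed parameters are Zariski dense in $(\C^*)^4$. It suffices to
express each condition as the nonvanishing of a nonzero Laurent polynomial
in $\tau_1,\dots,\tau_4$.

For three indices, the only relation among the $x^j$ is
$\sum n_jx^j=0$, with all $n_j\ne0$. The three lines fail to span exactly
when $\sum n_j\tau_jf_j$ and $\sum n_j\tau_j^{-1}\bar f_j$ are linearly
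dependent. In their determinant, the coefficient of $\tau_j/\tau_l$ for
$j\ne l$ is $n_jn_l\det(f_j,\bar f_l)$. It is nonzero if $|k_j|\ne|k_l|$,
and each triple contains such a pair.

With $r_j=(k_j^2+1)^{1/2}$, the points in (ii) are
$(ik_j,1,r_j\tau_j,-r_j/\tau_j)$. In their determinant, $\tau_1/\tau_2$
has coefficient $\pm ir_1r_2(k_3-k_4)\ne0$. In the polar form of the
quadric evaluated on two of them, $\tau_j/\tau_l$ has coefficient a
nonzero multiple of $r_jr_l$.
\end{proof}

Fix such parameters. Let $\rho\colon X\to X_0$ be the blowup of the four
lines, with exceptional divisors $E_j$. We keep the notation
$\pi,\sigma,L,H,F$ on $X$. The map $\pi$ has irreducible fibers and is a
submersion over $\RP^1$. Conjugation negates $H$ and $F$, and it sends
$E_1$ to $-E_2$ and $E_3$ to $-E_4$ in cohomology. The blowup does not
change $H_3$. Hence
\begin{equation}\label{eq:Xcohomology}
\begin{gathered}
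 b_2(X)=6,\qquad b_3(X)=2,\qquad [L]=0\in H_3(X),\\
 H^2(X)^\sigma=\Q(E_1-E_2)\oplus\Q(E_3-E_4).
\end{gathered}
\end{equation}

\subsection{The anticanonical system}
\begin{lemma}\label{lem:bpf}
The class $-K_X=2H-\sum E_j$ is base-point free and $(-K_X)^3=8$. The
morphism it defines is generically finite, with fibers of dimension at
most one.
\end{lemma}
\begin{proof}
The linear forms vanishing on $\ell_j$ and $\ell_l$ give sections of
$H-E_j-E_l$. Let $S_{jl}\subset X$ be their common zero set. The
four-dimensional space of linear forms vanishing on $\ell_j$ generates
$H-E_j$ at every point. For distinct $j,l,m$, Lemma~\ref{lem:generic}(i)
shows that this space is the sum of its subspaces vanishing on $\ell_l$
and on $\ell_m$. Thus $S_{jl}\cap S_{jm}=\emptyset$. Multiplying sections,
we find that the base locus of $-K_X$ lies in
\[
 (S_{12}\cup S_{34})\cap(S_{13}\cup S_{24})=\emptyset.
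\]
From $H^2E_j=0$, $HE_j^2=-1$ and $E_j^3=0$ we get
$(-K_X)^3=32-4\cdot6=8$.

By Lemma~\ref{lem:generic}(ii), the fiber of $\pi$ over $(1,0)$ is a del
Pezzo surface of degree four. A surface contracted to a point cannot meet
this fiber in a curve, so it must itself be a fiber of $\pi$. This is
impossible because $K_X^2F=4$.
\end{proof}

\subsection{The period}
Choose Thom forms $\eta_j$ of the $E_j$, supported in disjoint tubular
neighborhoods $U_j$ away from $L$, with $\eta_2=-\sigma^*\eta_1$ and
$\eta_4=-\sigma^*\eta_3$. The forms
\begin{equation}\label{eq:betagamma}
 \beta=(\eta_1-\eta_2)+(\eta_3-\eta_4),\qquad
 \gamma=(\eta_1-\eta_2)-(\eta_3-\eta_4)
\end{equation}
are invariant under $\sigma$ and represent a basis of $H^2(X)^\sigma$.

\begin{proposition}\label{prop:period}
There is a $\sigma$-invariant three-form $v$ on $X$ with
\[
 dv=\beta\gamma,\qquad \Bigl|\int_Lv\Bigr|=2.
\]
\end{proposition}
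\begin{proof}
Let $\nu_j$ be a Thom form of $\ell_j\subset X_0$ supported in
$\rho(U_j)$. The space $H^4_c(U_j)$ is dual to $H^2(E_j)$, which is
spanned by the restrictions of $H$ and $E_j$. Both $\eta_j^2$ and
$-\rho^*\nu_j$ pair with these classes to give $-1$ and $0$. Hence
$\eta_j^2=-\rho^*\nu_j+dv_j$, with $v_j$ compactly supported in $U_j$.

The lines are homologous, so $\nu_3+\nu_4-\nu_1-\nu_2=dv_0$ on $X_0$.
Since $\beta\gamma=\eta_1^2+\eta_2^2-\eta_3^2-\eta_4^2$, the form
$v=\rho^*v_0+v_1+v_2-v_3-v_4$ is a primitive of $\beta\gamma$. By Stokes'
theorem and Lemma~\ref{lem:linking},
\[
 2\int_Lv=\int_{\widehat L}J^*v_0=\int_\Gamma J^*dv_0=\pm4.
\]
Averaging $v$ over $\sigma$ changes neither $dv$ nor $v|_L$.
\end{proof}

\section{The double covers and the real locus}\label{sec:covers}
\subsection{The branch divisors}
Let $e=(e_0,\dots,e_m)$ be a basis of $H^0(X,-K_X)$ consisting of real
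sections. For a quadratic form $Q$ in $m+1$ variables, write
$\Delta_Q=\{Q(e)=0\}\subset X$.

\begin{lemma}\label{lem:branch}
There is a positive definite real form $Q$ such that $\Delta_Q$ is smooth
and $\pi|_{\Delta_Q}$ has no critical value in $\RP^1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bpf} and Bertini's theorem, $\Delta_Q$ is a smooth
divisor for all $Q$ in a nonempty open set of positive definite forms.
Suppose that each of these has a critical point over $\RP^1$. The
condition is semialgebraic, so on a smaller open set we can choose such a
point $P(Q)$ smoothly in $Q$.

Trivialize $K_X$ near $P$ and use a real local coordinate on $\CP^1$. At
$P$ we have $d(Q(e))=c\,d\pi$ for some $c\in\C$. Differentiating
$Q(e(P(Q)))=0$ in the direction of a real form $\dot Q$ gives
\[
 \dot Q(e(P))=-c\,d\pi(\dot P)\in c\R .
\]
On the other hand, $e(P)$ is a nonzero null vector of a definite form, so
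its real and imaginary parts are independent. Real linear forms, and hence
their squares, take every complex value on $e(P)$. This is a
contradiction.
\end{proof}

Fix such a $Q$, and let $D\to X$ be the double cover $\{z^2=Q(e)\}$ in the
total space of $-K_X$. Its canonical bundle is trivial. Denote its deck
involution by $\iota$ and its natural conjugation by $\sigma$. The map
$\pi\colon D\to\CP^1$ is a submersion over $\RP^1$. Its fiber over $(1,0)$
is a double cover of a del Pezzo surface branched along a smooth curve in
$|-2K|$. Thus the smooth fibers are K3 surfaces.

The real part of $-K_X|_L$ is $\Lambda^3TL$, which is trivial, and $Q(e)$
is positive on $L$. The fixed set of $\sigma$ in $D$ therefore has two
components $L_1,L_2$. Each maps diffeomorphically onto $L$, and $\iota$
exchanges them.

For general complex quadratic forms $Q',Q''$, the divisor
\[
 Q(e)\zeta_0^2+Q'(e)\zeta_0\zeta_1+Q''(e)\zeta_1^2=0
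\]
in $X\times\CP^1$ is smooth. This follows from Bertini's theorem where
$\zeta_1\ne0$, and from smoothness of $\Delta_Q$ where $\zeta_1=0$. We
also take $Q(e),Q'(e),Q''(e)$ linearly independent. Let $Z$ be the double
cover branched along this divisor. The fiber of $Z\to\CP^1$ at $\zeta_1=0$
is $D$, and the Hurwitz formula shows that $-K_Z$ is the pullback of
$\mathcal O_{\CP^1}(1)$. Hence $D$ is a smooth anticanonical divisor of $Z$
with trivial normal bundle.

\subsection{Topology of the covers}
\begin{lemma}\label{lem:covers}
The manifolds $D$ and $Z\setminus D$ are simply connected. Pullback gives
isomorphisms
\[
 H^k(X)\cong H^k(D)\quad(k\leq2),\qquad
 H^k(X)\cong H^k(Z\setminus D)\quad(k\leq3).
\]
\end{lemma}
\begin{proof}
Suppose that a morphism from a smooth variety onto a smooth curve has
connected general fiber and is submersive at some point of every fiber.
Then the fundamental groups of the general fiber, the total space and the
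base form an exact sequence~\cite[Lemma~1.5]{Nori}.

The real section $\{x=0,\ y_2=0\}$ of $X\to\CP^1$ has anticanonical degree
zero. Since $Q(e)$ is nonzero at its real points, it misses $\Delta_Q$ and
lifts to a section of the K3 fibration $D\to\CP^1$. Thus $\pi_1(D)=1$. The
smooth fibers of $Z\setminus D\to\C$ are diffeomorphic to $D$, and no
fiber lies in the ramification divisor. Thus $\pi_1(Z\setminus D)=1$.

Now let $P$ be $X$ or $X\times\CP^1$, of dimension $n$. Let $U\subset P$
be the complement of the branch divisor, and $\mathcal S$ the sign local
system of the cover on $U$. The anticanonical map of $X$ induces a proper,
generically finite morphism $g$ from $U$ to an affine variety. Its fibers
have dimension at most one by Lemma~\ref{lem:bpf}. Thus
$R^jg_*\mathcal S$ vanishes for $j>2$ and has support of dimension at most
$n-2$ for $j=1,2$. By Artin's vanishing theorem, a constructible sheaf on
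an affine variety has no cohomology above the dimension of its support.
The Leray spectral sequence gives $H^k(U;\mathcal S)=0$ for $k>n$, so
$H^k_c(U;\mathcal S)=0$ for $k<n$ by duality. The latter group is the
anti-invariant cohomology of the double cover. This proves the assertion
for $D$ and gives $H^k(Z)=H^k(X\times\CP^1)$ for $k\leq3$.

The Gysin map $H^2(D)\to H^4(Z)$ multiplies a class from $X$ by the point
class of $\CP^1$, so it is injective. The Gysin sequence now yields
$H^2(Z\setminus D)=H^2(Z)/\Q[D]=H^2(X)$ and
$H^3(Z\setminus D)=H^3(Z)=H^3(X)$.
\end{proof}

\subsection{Harmonic one-forms}
Pull back to $D$ an ample class $\kappa$ on $X$ with
$\sigma^*\kappa=-\kappa$. For $n\geq1$, let $\omega_n$ be the Ricci-flat
K\"ahler form in $\kappa+nF$. Uniqueness gives
$\sigma^*\omega_n=-\omega_n$ and $\iota^*\omega_n=\omega_n$. In
particular, $L_1$ and $L_2$ induce the same metric on $L$. Let $g_n$ be
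its lift to $\widehat L$.

\begin{proposition}\label{prop:harmonic}
For large $n$, no nonzero harmonic one-form on $(\widehat L,g_n)$ has a
zero.
\end{proposition}
\begin{proof}
We first describe the pointed limits of $(\widehat L,g_n)$. Fix a K\"ahler
form $\omega_0$ on $D$. Over a neighborhood of $\RP^1$ whose closure
contains no critical value, Tosatti's estimates give
\begin{equation}\label{eq:collapse}
 c^{-1}(\omega_0+n\pi^*\omega_{\rm FS})\leq\omega_n
 \leq c(\omega_0+n\pi^*\omega_{\rm FS}),
\end{equation}
with $c$ independent of $n$. Moreover, Ricci-flat K\"ahler metrics on a
ball that are uniformly equivalent to the Euclidean metric satisfy uniform
interior bounds of all orders. See~\cite{Tosatti}, and
\cite[Section~2]{TZ} for both statements in this form.

Take points $P_n\in L_1$, converging after passage to a subsequence to a
point in a K3 fiber $S$. Trivialize $\pi$ near $S$, smoothly and
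$\sigma$-equivariantly. In a real local coordinate on the base, put
$\zeta=\sqrt n\,(\pi-\pi(P_n))$. By the estimates just quoted, a
subsequence of the metrics converges smoothly on compact sets to a
$\sigma$-invariant Ricci-flat K\"ahler metric on $\C\times S$ that is
uniformly equivalent to a product.

For this metric the function $r=\Re\zeta$ is harmonic and has bounded
gradient. Bochner's formula gives $\Delta|dr|^2=2|\nabla dr|^2$. The metric
is complete with quadratic volume growth, so bounded subharmonic functions
are constant. Hence $dr$ is parallel. As $r$ is $\sigma$-invariant, its
gradient is tangent to the fixed set. Consequently every sequence of base
points in $(\widehat L,g_n)$ has a subsequence with limit a Riemannian
product $\R\times T^2$, whose slices are limits of the tori
$\{\phi=\mathrm{const}\}$.

A bounded closed and coclosed one-form on such a product equals $\eta+df$,
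where $\eta$ is harmonic on $T^2$ and $f$ is a harmonic function of at most
linear growth. Separation of variables gives $df=a\,dr$ with $a\in\R$. A
nonzero $\eta$ is the real part of a holomorphic form on an elliptic curve.
Thus $\eta+a\,dr$ either vanishes identically or has no zero.

For a harmonic form $\lambda$ on $\widehat L$, define
\[
 I(\lambda)=\Bigl([\lambda|_{T^2}],\int_{T^2}*\lambda\Bigr)
 \in H^1(T^2;\R)\oplus\R,\qquad T^2=\{\phi=\mathrm{const}\}.
\]
This does not depend on the value of $\phi$. Suppose that for infinitely
many $n$ there is a harmonic form $\lambda_n$ that has a zero and satisfies
$\max|\lambda_n|=1$. Elliptic estimates allow us to pass to smooth pointed
limits. The limit based at maximum points is nonzero, so a subsequence of
$I(\lambda_n)$ has a nonzero limit. Along a further subsequence, the limit
based at zeros vanishes identically, so $I(\lambda_n)\to0$. This is a
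contradiction.
\end{proof}

Fix such an $n$ and write $\omega=\omega_n$. Any basis of the harmonic
one-forms on $\widehat L$ is then a coframe. Choose a basis
$\lambda_1,\lambda_2,\lambda_3$ on which the deck involution has signs
$+,-,-$. The form $\lambda_1$ descends to $L$. The form $\lambda_2$
descends to a form with values in the sign local system $\cL$ of
$\widehat L\to L$. We have
\begin{equation}\label{eq:Lbetti}
 b(L)=(1,1,1,1),\qquad b(L;\cL)=(0,2,2,0).
\end{equation}

\section{The resolution and the gluing}\label{sec:gluing}
\subsection{The asymptotically cylindrical \texorpdfstring{$G_2$}{G2} manifold}
Let $\Omega$ be a holomorphic volume form on $D$, normalized by $\omega$,
with $\sigma^*\Omega=\bar\Omega$. On $D\times\R$, the torsion-free $G_2$
structure
\begin{equation}\label{eq:phi}
 \varphi=dt\,\omega+\Re\Omega,\qquad
 *\varphi=\tfrac12\omega^2-dt\,\Im\Omega
\end{equation}
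is invariant under $(\sigma,-1)$. The fixed set is
$(L_1\sqcup L_2)\times\{0\}$. A nonzero tangent direction along this set
defines a complex structure on the normal space by cross product. It
therefore defines a resolution of the normal cone $\R^4/\{\pm1\}$ by the
Eguchi--Hanson space $\EH$. The opposite direction gives the same
resolution with the exceptional sphere oppositely oriented.

Let $N$ be the resolution of $(D\times\R)/\langle(\sigma,-1)\rangle$
defined by $\lambda_1$ along $L_1$ and by $\pm\lambda_2$ along $L_2$. It has
one end, with cross-section $D$.

\begin{proposition}\label{prop:N}
The manifold $N$ has a torsion-free $G_2$ structure $\varphi_N$ that
converges exponentially, with all derivatives, to~\eqref{eq:phi}.
\end{proposition}
\begin{proof}
First consider the compact orbifold
$(D\times\R/2\Z)/\langle(\sigma,-1)\rangle$, with the same resolution data
at $t=0$ and $t=1$. The forms $\lambda_1,\lambda_2$ are closed, coclosed
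and nowhere zero. Under this hypothesis Joyce and Karigiannis construct,
for small $\varepsilon>0$, a closed $G_2$ structure $\varphi_\varepsilon$
and a closed four-form $\psi_\varepsilon$ on the resolution
\cite[Sections~6.2--6.4]{JK}; twisted forms are covered by
\cite[Section~6.5]{JK}. They equal $\varphi$ and $*\varphi$ outside small
tubular neighborhoods of the singular set. For some constants $a,K>0$, the
three-form $\chi_\varepsilon=\varphi_\varepsilon-*\psi_\varepsilon$ and the
metric of $\varphi_\varepsilon$ satisfy
\begin{equation}\label{eq:JK}
\begin{gathered}
 \|\chi_\varepsilon\|_{C^0}<K\varepsilon^{a},\qquad
 \|\chi_\varepsilon\|_{L^2}<K\varepsilon^{7/2+a},\qquad
 \|d^*\chi_\varepsilon\|_{L^{14}}<K\varepsilon^{-1/2+a},\\
 \inj>\varepsilon/K,\qquad \|\Rm\|_{C^0}<K\varepsilon^{-2}.
\end{gathered}
\end{equation}
Cut the resolution along $t=1/2$, keep the half containing $t=0$, and
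attach the cylinder $D\times[1/2,\infty)$. This gives forms on $N$ that are
exactly cylindrical on the end. Since $\chi_\varepsilon$ vanishes there,
they still satisfy~\eqref{eq:JK} for small $\varepsilon$.

We now use the theorem of Kovalev and Nordstr\"om~\cite[Theorem~3.1]{KN}.
It provides $r_0>0$, depending only on $K$, with the following property.
Let $\varphi'$ be a closed $G_2$ structure on a manifold with a cylindrical
end, on which it is cylindrical and torsion-free. Let $\chi$ be a compactly
supported three-form with $d^*\chi=d^*\varphi'$. Suppose that for some
$0<r<r_0$,
\begin{equation}\label{eq:KN}
\begin{gathered}
 \|\chi\|_{C^0}<Kr^{1/2},\qquad \|\chi\|_{L^2}<Kr^4,\qquad
 \|d^*\chi\|_{L^{14}}<K,\\
 \inj>r/K,\qquad \|\Rm\|_{C^0}<Kr^{-2}.
\end{gathered}
\end{equation}
Then $\varphi'$ becomes torsion-free after addition of an exact form that
decays exponentially with all derivatives.

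Multiply all lengths on $N$ by $c=\varepsilon^{2a-1}$. The three norms in
the first line of~\eqref{eq:JK} are multiplied by $1$, $c^{7/2}$ and
$c^{-1/2}$. Thus~\eqref{eq:JK} turns into~\eqref{eq:KN} with
$r=c\varepsilon=\varepsilon^{2a}$. Apply the theorem for small
$\varepsilon$ and scale back.
\end{proof}

\subsection{The exceptional class}\label{sec:exceptional}
The resolution map is a proper map of degree one between oriented rational
homology manifolds. Pushforward is therefore a left inverse of pullback in
cohomology. The nontrivial fibers are two-spheres, with orientation system
trivial over $L_1$ and equal to $\cL$ over $L_2$. The Leray spectral
sequence gives
\begin{equation}\label{eq:Ncohomology}
 H^k(N)=H^k(D)^\sigma\oplus H^{k-2}(L_1)\oplus H^{k-2}(L_2;\cL).
\end{equation}
The last two summands form the kernel of pushforward, so they restrict to
zero on the end.

Let $\xi$ be a Thom form of the exceptional set over $L_1$, supported in a
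small neighborhood. By~\eqref{eq:Lbetti}, its class spans the exceptional
part of $H^2(N)$. Orient $L_1$ and $L_2$ by $\Re\Omega$.

\begin{lemma}\label{lem:square}
For small $t_0>0$, we have $[\xi^2]=\pm2\PD[L_1\times\{t_0\}]$ in the
compactly supported cohomology of the resolved neighborhood of $L_1$. The
sign depends only on the orientation conventions.
\end{lemma}
\begin{proof}
Let $\nu$ be the normal bundle of $L_1$ in $D\times\R$. Contraction with
$\varphi$ identifies $TL_1$ with the span of a hyperk\"ahler triple on
$\nu$. It sends the direction $\lambda_1$ to the K\"ahler form and
$\lambda_1^\perp$ to the real parts of the $(2,0)$-forms. On $\widehat L$,
the projection of $\lambda_2$ to $\lambda_1^\perp$ has no zero, so
$\Lambda^2_\C\nu$ is trivial there. Also $\partial_t$ is a nowhere-zero
section of $\nu$. The lift of $\nu$ thus has a complex frame beginning with
$\partial_t$.

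The resolved neighborhood is therefore doubly covered by
$\widehat L\times\EH$, and $L_1\times\{t_0\}$ lifts to a cycle homologous
to $\widehat L\times\{\mathrm{pt}\}$. On the cover the assertion holds
because the exceptional sphere has self-intersection $-2$. Pullback to a
finite cover is injective.
\end{proof}

\subsection{The torsion-free \texorpdfstring{$\Spin(7)$}{Spin(7)} structure}
Truncate $Z\setminus D$ and $S^1\times N$, and identify their boundaries
with $S^1\times D$. This defines the compact manifold $M$
of~\eqref{eq:M}.

\begin{proposition}\label{prop:existence}
The manifold $M$ admits a torsion-free $\Spin(7)$ structure.
\end{proposition}
\begin{proof}
The map $Z\to X\times\CP^1$ is finite, so $[\omega]=\kappa+nF$ is the
restriction of a K\"ahler class on $Z$. Haskins, Hein and
Nordstr\"om~\cite[Theorem~D and Section~4]{HHN} prove that the complement
of a smooth connected anticanonical divisor with trivial normal bundle in a
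compact K\"ahler manifold has an exponentially asymptotically cylindrical
Calabi--Yau structure in the given K\"ahler class. Its limit is the product
of a flat cylinder with the Ricci-flat metric on the divisor in the
restricted class. After a change of phase, the limiting forms on
$Z\setminus D$ are
\[
 dt'\,ds+\omega,\qquad (ds-i\,dt')\,\Omega,
\]
where $t'\to\infty$ along the end and $s$ is arc length on a circle. The
associated Cayley form $\Phi_+$ has limit
\[
 \Phi_\infty=dt'\,ds\,\omega+\tfrac12\omega^2+ds\,\Re\Omega
 +dt'\,\Im\Omega .
\]
On $S^1\times N$, with a circle of the same length, put
$\Phi_-=ds\,\varphi_N+*\varphi_N$. By~\eqref{eq:phi}, its limit is also
$\Phi_\infty$ under the identification $t=2T-t'$.

The closed forms $\Phi_\pm-\Phi_\infty$ have exponentially decaying
primitives on the ends, obtained by integration from infinity. Cut off
these primitives for $T-2\leq t'\leq T-1$ and $T-2\leq t\leq T-1$, and glue
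at $t=t'=T$. We obtain a closed four-form $\Psi_T$ on $M$. On the two
cutoff regions, project it pointwise to the nearest Cayley form, using the
cylindrical metric. This gives a $\Spin(7)$ structure $\Phi_T$. The
difference $\chi_T=\Psi_T-\Phi_T$ satisfies $d\Phi_T+d\chi_T=0$. Its
support has bounded volume, and it tends to zero in every $C^k$ norm as
$T\to\infty$. The curvature of $\Phi_T$ is bounded above and its
injectivity radius is bounded below, uniformly in $T$.

Joyce's theorem~\cite[Theorem~13.6.1]{JoyceBook} states that for each $K$
there is $r_0>0$ such that a compact eight-manifold has a torsion-free
$\Spin(7)$ structure whenever it has a $\Spin(7)$ structure $\Phi$ and a
four-form $\chi$ with $d\Phi+d\chi=0$ and
\[
 \|\chi\|_{L^2}\leq Kr^{13/3},\quad \|d\chi\|_{L^{10}}\leq Kr^{7/5},\quad
 \inj\geq r/K,\quad \|\Rm\|_{C^0}\leq Kr^{-2}
\]
for some $0<r\leq r_0$. Choose $K$ from the uniform bounds on $\Phi_T$, and
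multiply all lengths by $r=r_0$. The last two inequalities then hold
uniformly in $T$, and the first two hold when $T$ is large.
\end{proof}

\section{Topology, nonformality and holonomy}\label{sec:topology}
\subsection{The fundamental group and the second Betti number}
\begin{proposition}\label{prop:b2}
The manifold $M$ is simply connected. Restriction gives
$H^2(M)\cong H^2(N)$, and this space has dimension three.
\end{proposition}
\begin{proof}
The space $D\times\R$ is simply connected and $(\sigma,-1)$ has fixed
points, so the quotient is simply connected~\cite{Armstrong}. The normal
cones and their Eguchi--Hanson replacements are both simply connected.
Hence $\pi_1(N)=1$ by van Kampen's theorem. The inclusion
$S^1\times D\to S^1\times N$ is then an isomorphism on fundamental groups,
and $\pi_1(M)=\pi_1(Z\setminus D)=1$ by Lemma~\ref{lem:covers}.

In the Mayer--Vietoris sequence of~\eqref{eq:M}, the maps
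\[
 H^1(S^1\times N)\to H^1(S^1\times D),\qquad
 H^2(Z\setminus D)\to H^2(S^1\times D)
\]
are isomorphisms, the second by Lemma~\ref{lem:covers}. Thus
$H^2(M)\cong H^2(S^1\times N)=H^2(N)$. By~\eqref{eq:Ncohomology} and
Lemma~\ref{lem:covers}, this is $H^2(X)^\sigma\oplus\Q[\xi]$. It has
dimension three by~\eqref{eq:Xcohomology}.
\end{proof}

\subsection{The Massey products}\label{sec:products}
We first transport invariant forms from $X$ to $M$. Choose a smooth
equivariant self-map of $D\times\R$ that equals the tubular projection near
the fixed set and the identity outside a slightly larger tube, by radial
interpolation. Compose it with $D\times\R\to X$. The pullback of a
$\sigma$-invariant form is invariant, and near the fixed set it is pulled
back from $L_1\sqcup L_2$. It therefore defines a smooth form on $N$. Next,
deform the map $Z\setminus D\to X$ on the end so that it equals the
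projection $\R\times S^1\times D\to X$ far along the end. The two pullbacks
agree on the neck. We obtain a homomorphism of differential graded algebras
\[
 \Omega^*(X)^\sigma\longrightarrow\Omega^*(M).
\]
Keep the names $\beta,\gamma,v$ for the images of the forms
in~\eqref{eq:betagamma} and Proposition~\ref{prop:period}. We may assume
that on the support of $\xi$ the forms $\beta,\gamma$ vanish and $v$ is
pulled back from $L_1$.

Let $\theta$ be the multiple of $ds$ with integral one. Extend $\xi$ and
$\alpha=\xi\theta$ by zero from $S^1\times N$ to $M$, and put
\[
 A=[\alpha],\qquad B=[\beta],\qquad C=[\gamma],\qquad W=[\xi].
\]
These classes are rational, and $B,C,W$ form a basis of $H^2(M)$ by
Proposition~\ref{prop:b2}. We have $\alpha\beta=\gamma\xi=0$ and
$\beta\gamma=dv$.

By Lemma~\ref{lem:square}, the form $\xi\alpha=\xi^2\theta$ is Poincar\'e
dual to $\pm2$ times the cycle
$\{\mathrm{pt}\}\times L_1\times\{t_0\}$. Slide this cycle along the neck
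into $Z\setminus D$. Its image under the isomorphism
$H_3(Z\setminus D)\cong H_3(X)$ of Lemma~\ref{lem:covers} is $[L]=0$. Hence
$\xi\alpha$ is exact on $M$. Finally, Lemma~\ref{lem:square} and
Proposition~\ref{prop:period} give
\[
 \Bigl|\int_M\alpha v\xi\Bigr|=\Bigl|\int_N\xi^2v\Bigr|
 =2\Bigl|\int_Lv\Bigr|=4.
\]
Lemma~\ref{lem:cyclic} now proves the assertion
about~\eqref{eq:fourproducts}, and $M$ is nonformal over $\Q$ and $\R$.

\subsection{Holonomy and minimality}
A torsion-free $\Spin(7)$ structure on a compact simply connected manifold
has holonomy $\Spin(7)$, $\mathrm{SU}(4)$, $\mathrm{Sp}(2)$ or
$\mathrm{SU}(2)\times\mathrm{SU}(2)$~\cite[Theorem~10.6.1]{JoyceBook}. The
three proper subgroups give K\"ahler metrics, which $M$ cannot carry
by~\cite{DGMS}. The structure of Proposition~\ref{prop:existence} therefore
has full holonomy.

For minimality, let $(M',\Phi)$ be any compact manifold with holonomy
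$\Spin(7)$. It is simply connected, and $a\mapsto\int a^2\Phi$ is negative
definite on $H^2(M';\R)$~\cite[Section~10.6]{JoyceBook}. Multiplication by
$[\Phi]$ is thus an isomorphism $H^2\to H^6$. A closed simply connected
eight-manifold with such a class and with $b_2\leq2$ is
formal~\cite[Theorem~4]{Cavalcanti}. Theorem~\ref{thm:main} follows.

\appendix
\section{The seven-dimensional example}\label{sec:G2}
We prove Theorem~\ref{thm:G2}. The orbifold
$(D\times\R/2\Z)/\langle(\sigma,-1)\rangle$ has four singular components.
Let $Y$ be its resolution defined by $\lambda_1$ on both components at
$t=0$ and by $\pm\lambda_2$ on both components at $t=1$. It carries a
torsion-free $G_2$ structure by~\cite[Theorem~6.4 and Section~6.5]{JK}.

The orbifold is the quotient of $D\times\R$ by a group generated by two
involutions with fixed points. As in Proposition~\ref{prop:b2}, it follows
that $Y$ is simply connected. Its holonomy is therefore
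$G_2$~\cite[Proposition~10.2.2]{JoyceBook}. The argument
for~\eqref{eq:Ncohomology} gives
\[
 H^k(Y)=H^k(D)^\sigma\oplus H^{k-1}(D)^{-\sigma}
 \oplus H^{k-2}(L)^{\oplus2}\oplus H^{k-2}(L;\cL)^{\oplus2},
\]
where the superscript $-\sigma$ denotes the anti-invariant part. Thus
$b_2(Y)=2+2=4$. Appendix~\ref{sec:betti} shows that $H^3(D)^\sigma$ has
dimension $35$, so $b_3(Y)=35+4+2+4=45$.

Transport $\beta,\gamma,v$ to $Y$ as in Section~\ref{sec:products}. Let
$\xi_1,\xi_2$ be Thom forms of the two exceptional sets at $t=0$. The proof
of Lemma~\ref{lem:square} applies to both with the same sign, so
\begin{equation}\label{eq:G2square}
 [(\xi_1+\xi_2)(\xi_1-\xi_2)]
 =\pm2\PD\bigl([L_1\times\{t_0\}]-[L_2\times\{t_0\}]\bigr).
\end{equation}
The rational variety $X$ has no holomorphic three-form, so
$\iota^*\Omega=-\Omega$. Hence $L_1$ and $L_2$ induce opposite orientations
on $L$. The class $[L_1]-[L_2]$ is then $\iota$-invariant. Under
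$H_3(D)^\iota\cong H_3(X)$ it corresponds to $\pm2[L]=0$.
Thus~\eqref{eq:G2square} vanishes.

The product $\langle[\xi_1+\xi_2],[\beta],[\gamma]\rangle$ is defined and
contains the class of $(\xi_1+\xi_2)v$. The class $[\xi_1-\xi_2]$
annihilates both outer entries. Its pairing with every element of the
product is therefore
\[
 \int_Y(\xi_1^2-\xi_2^2)v=\pm2\Bigl(\int_{L_1}v-\int_{L_2}v\Bigr)
 =\pm4\int_Lv=\pm8.
\]
So the product does not contain zero.

\section{Betti numbers and signature}\label{sec:betti}
\subsection{Euler characteristics}
For a smooth divisor $\Delta$ in a compact complex manifold $P$, adjunction
gives $\chi(\Delta)=\int_Pc(P)\Delta/(1+\Delta)$. By Lemma~\ref{lem:bpf},
rationality and~\eqref{eq:Xcohomology}, the Chern numbers of $X$ are
\[
 c_1^3=8,\qquad c_1c_2=24,\qquad c_3=12.
\]
The branch divisor of $D$ has class $2c_1$ and Euler characteristic
$2c_1c_2+4c_1^3=80$. That of $Z$ has class $2c_1+2f$, where $f$ is the point
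class of $\CP^1$. Its Euler characteristic is
\[
 2(2c_1c_2+c_3)-8(c_1^3+c_1c_2)+40c_1^3-64c_1^3=-328.
\]
Therefore $\chi(D)=24-80=-56$ and $\chi(Z)=48+328=376$. Products with a
circle contribute nothing, so
\[
 \chi(M)=\chi(Z)-\chi(D)=432.
\]
Since $b_2(D)=6$, we also get $b_3(D)=70$. Conjugation reverses the
orientations of $D$ and $X$, so both of its eigenspaces in degree three are
isotropic. Hence $\dim H^3(D)^\sigma=35$ and $\dim H^3(X)^\sigma=1$.

\subsection{The remaining numbers}
Restriction to the neck is surjective in degree two. By Mayer--Vietoris and
Lemma~\ref{lem:covers}, $H^3(M)$ is the kernel of
\[
 H^3(X)\oplus H^3(N)\oplus H^2(N)\theta\longrightarrow
 H^3(D)\oplus H^2(D)\theta .
\]
The map $H^3(X)\to H^3(D)$ is injective and $\sigma$-equivariant.
Equation~\eqref{eq:Ncohomology} then gives
\[
 H^3(M)\cong H^3(X)^\sigma\oplus H^1(L)\oplus H^1(L;\cL)\oplus\Q A .
\]
Thus $b_3(M)=1+1+2+1=5$, and $\chi(M)=432$ forces $b_4(M)=434$.

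For a compact manifold with holonomy $\Spin(7)$, the equality
$\widehat A=1$ is equivalent to $3\sgn-\chi=48$
\cite[Theorem~10.6.1]{JoyceBook}. Hence $\sgn(M)=160$, $b_4^+=297$ and
$b_4^-=137$, as stated in Corollary~\ref{cor:numerical}.

\end{document}
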